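\documentclass{amsart}
\usepackage{amssymb,amscd}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Om}{\Omega}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\bE}{\mathbf E}
\newcommand{\hE}{\widehat{\mathbf E}}

\title{The boundary map for the fiber of the pinch map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_n$ be the fiber of the pinch map on the mod $p$ Moore space
$P^{2n+1}$. For $p\ge5$ the boundary map $\Om^2S^{2n+1}\to\Om F_n$ is shown
to factor through $S^{2n-1}$. It follows that the fiber $W_n$ of the double
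suspension is the double loop space of an Anick space for every $n$, as
conjectured by Cohen, Moore and Neisendorfer. For $p=3$ we show that $W_n$
is a double loop space.
\end{abstract}

\maketitle

\section{Introduction}

Let $P^k=S^{k-1}\cup_pe^k$ and let $F_n$ be the fiber of the pinch map
$q\colon P^{2n+1}\to S^{2n+1}$. Cohen, Moore and Neisendorfer \cite{CMN1}
studied the fibration sequence
\[
\Om^2S^{2n+1}\xrightarrow{\ \partial_n\ }\Om F_n\longrightarrow
\Om P^{2n+1}\longrightarrow\Om S^{2n+1}
\]
and obtained a $p$--local splitting
\begin{equation}\label{split}
\Om F_n\simeq S^{2n-1}\times\prod_{k\ge1}S^{2np^k-1}\{p^2\}\times\Om P_n .
\end{equation}
Here $P_n$ is a wedge of Moore spaces and $S^l\{d\}$ is the fiber of the
degree $d$ map. The first component $\bar\partial_0$ of $\partial_n$ leads to
the exponent theorem for spheres \cite{CMN2}. The question is whether the
components
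\[
\bar\partial_k\colon\Om^2S^{2n+1}\longrightarrow S^{2np^k-1}\{p^2\},
\qquad k\ge1,
\]
are null homotopic. For mod $p^r$ Moore spaces with $r>1$, Neisendorfer
\cite{N2} proved that they are. For $r=1$, Gray \cite[Theorems 1.2, 1.3]{G3}
expressed each $\bar\partial_k$ in terms of the case $k=1$, and factored it
through the classifying space $BW_n$ of the fiber of the double suspension.

Gray also showed that their vanishing would settle a second problem. Let
\[
\Om^2S^{2n+1}\xrightarrow{\ \pi_n\ }S^{2n-1}\longrightarrow T_n
\longrightarrow\Om S^{2n+1}
\]
be Anick's fibration \cite{An,GT2}, with $E^2\pi_n\simeq p$. It was
conjectured in \cite{CMN3} that $W_n\simeq\Om^2T_{np}$. The stronger form
$BW_n\simeq\Om T_{np}$ is Conjecture E of \cite{G4}. The cases I know of in
the literature are $n=1$ (Selick \cite{S}), $n=p$ (Theriault \cite{T2}), and
$n=9,27$ for $p=3$ (Amelotte \cite{Am}); they correspond to elements of
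Kervaire invariant one. We settle both problems for $p\ge5$.

\begin{theorem}\label{A}
If $p\ge5$ and $n\ge1$, then $\partial_n$ is homotopic to the composition
\[
\Om^2S^{2n+1}\xrightarrow{\ \pi_n\ }S^{2n-1}\xrightarrow{\ i\ }\Om F_n ,
\]
where $i$ is the inclusion of the bottom cell. Thus $\bar\partial_k$ is null
homotopic for all $k\ge1$, and
\[
\Om^2P^{2n+1}\simeq\Om T_n\times\prod_{k\ge1}\Om S^{2np^k-1}\{p^2\}
\times\Om^2P_n .
\]
\end{theorem}

\begin{theorem}\label{B}
If $p\ge5$ and $n\ge1$, the looped James--Hopf invariant
$\Om^2S^{2n+1}\to\Om^2S^{2np+1}$ lifts to $\Om^2P^{2np+1}$, and
$BW_n\simeq\Om T_{np}$. In particular $W_n\simeq\Om^2T_{np}$.
\end{theorem}

\begin{theorem}\label{C}
If $p=3$, then $W_n$ is a double loop space for every $n\ge1$.
\end{theorem}

Theorems \ref{A} and \ref{B} are proved in Section 7, and Theorem \ref{C} in
Section 8. For $p=3$ the argument does not identify the double delooping
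with Anick's space, and Theorem \ref{A} remains open.

The main point is to lift the looped James--Hopf invariant to $\Om T_{np}$.
The obstruction is a map $\Sigma\Om^2S^{2n+1}\to BW_{np}$. In Section 5 we
show that it extends over $\Om S^{2n+1}$, so that it is described by a
sequence of homotopy classes. In Section 6 the loop multiplication is used to
dispose of these classes. The clutching arguments come from \cite{G2}, and
the use of the exponent of $BW_n$ to extend maps is the idea of Gray and
Theriault \cite{GT2}. The map $h$ of Section 3 is a version of the Hopf
invariant of \cite{G3}. The use of a cone on a product in Section 5 is close
in spirit to Burklund's work on Moore spectra \cite{Bu}.

We work locally at an odd prime $p$. An H--space is \emph{abelian} if it is
homotopy associative and commutative with a homotopy inverse. It has
\emph{exponent $p$} if its $p$th power map is null homotopic. The James
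construction on $A$ is $A_\infty$, and we abbreviate
\[
m=np,\qquad J=S^{2n}_\infty,\qquad J'=S^{2m}_\infty,\qquad W=BW_m .
\]

\section{Anick's fibration}

This section lists the results that we quote.

By \cite{G2,T1} there is a fibration
\[
S^{2n-1}\xrightarrow{E^2}\Om^2S^{2n+1}\xrightarrow{\ \nu\ }BW_n .
\]
The space $BW_n$ is a $(2np-3)$--connected abelian H--space of exponent $p$
with finite homotopy groups, and $\nu$ is an H--map. For $p\ge5$ the spaces
$S^{2n-1}$ and $S^{2n-1}\{p\}$ are abelian H--spaces, and the second has
exponent $p$ \cite{Ad,N1}.

Let $\partial\colon J\to F_n$ be the connecting map, so that
$\partial_n=\Om\partial$. The space $F_n$ has one cell in each dimension
$2nj$, and $\partial$ has degree $p$ on it for $j>0$. By \cite{G1} there is a
homotopy pushout
\begin{equation}\label{push}
\begin{CD}
S^{2n}\times J @>{\mu}>> J\\
@V{p\times1}VV @VV{\partial}V\\
S^{2n}\times J @>>> F_n
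\end{CD}
\end{equation}
in which $\mu$ is the multiplication.

The following is in \cite[Section 3]{GT2}. There is a map
$\epsilon\colon F_n\to J$ with $\epsilon\partial\simeq p$, whose fiber $E_n$
is also the fiber of $P^{2n+1}\to S^{2n+1}\{p\}$. The map $\nu$ extends to
$\nu^E\colon E_n\to BW_n$. The pull back of $E_n$ along $\partial$ is
$X_n=\Om S^{2n+1}\{p\}$, the fiber of $p\colon J\to J$. Write
$f\colon X_n\to BW_n$ for the restriction of $\nu^E$. The fibers $T_n$ of $f$
and $R_n$ of $\nu^E$ form a diagram of fibration sequences
\[
\begin{CD}
\Om J @>{\pi_n}>> S^{2n-1} @>>> T_n @>>> J\\
@V{\partial_n}VV @| @VVV @VV{\partial}V\\
\Om F_n @>{\varphi_0}>> S^{2n-1} @>>> R_n @>>> F_n
\end{CD}
\]
with $E^2\varphi_0\simeq\Om\epsilon$ and $\varphi_0i\simeq1$.

Finally let $p\ge5$. Besides \eqref{split}, we use these facts from
\cite{CMN1}; see also \cite[Section 3 and Appendix]{G3}.
\begin{itemize}
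\item $P_n$ is a wedge of Moore spaces $P^l$ with $l\ge4n$, and
$\Om P_n\to\Om F_n\to\Om P^{2n+1}$ has a left homotopy inverse.
\item $\Sigma\Om F_n$ is a wedge of $S^{2n}$ and mod $p$ and mod $p^2$ Moore
spaces.
\item The homology of $H_*(\Om F_n;\Z/p)$ under the Bockstein is
$\Lambda(\tau_0,\tau_1,\dots)\otimes\Z/p[\sigma_1,\sigma_2,\dots]$, with
primitive generators of dimensions $2np^k-1$ and $2np^k-2$. Each $\tau_k$ has
nonzero homology suspension.
\end{itemize}

\section{Products of Hopf invariants}

Let $a$ and $b$ be positive even integers, and identify $S^a_\infty$ with the
abelian H--space $\Om S^{a+1}$. For a loop $\beta\colon S^1\to S^{b+1}$ put
$\Sigma^l\beta=1_{S^l}\wedge\beta$. The formula
$\alpha\cdot\beta=\Sigma^a\beta\circ\alpha$ defines an associative pairing
\[
S^a_\infty\wedge S^b_\infty\to S^{a+b}_\infty .
\]
For fixed $\beta$ it is the multiplicative extension of
$\Sigma^{a-1}\beta\colon S^a\to S^{a+b}$. It is biadditive on homotopy
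classes of maps from any space $Y$, since odd spheres are H--spaces.

Let $V$ be an abelian H--space. For $\alpha\in[Y,S^a_\infty]$ and
$w\in[Y,\Om^aV]$, define $\alpha\cdot w\in[Y,V]$ by applying the
multiplicative extension of $w(y)$ to $\alpha(y)$. Let
$\gamma_j\colon S^a_\infty\to S^{aj}_\infty$ be the James--Hopf invariant. By
James' splitting \cite{J}, every class in $[S^a_\infty\times Y,V]$ has a
unique expansion
\begin{equation}\label{expand}
w_0+\sum_{j\ge1}\gamma_j\cdot w_j,\qquad w_j\in[Y,\Om^{aj}V],
\end{equation}
and is determined by its pull backs to the spaces $(S^a)^j\times Y$.

Checking on products of spheres shows that the first pairing is commutative,
that the second is a module structure natural for H--maps, and that
\begin{equation}\label{divided}
\begin{aligned}
\gamma_i\cdot\gamma_j&=\tbinom{i+j}{i}\gamma_{i+j},&
\gamma_j(zw)&=\textstyle\sum_i\gamma_i(z)\cdot\gamma_{j-i}(w),\\
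\gamma_j\circ\gamma_i&=\tfrac{(ij)!}{j!\,(i!)^j}\gamma_{ij},&
\gamma_j(\alpha\cdot\beta)&=\alpha^j\cdot\gamma_j(\beta),
\end{aligned}
\end{equation}
with $\gamma_0=1$ (compare \cite{BS}). Indeed, $\gamma_j$ of a word of maps
into $S^a$ is the sum of the smash products of its $j$--letter subwords. A
smash product with a repeated coordinate is null, and permutations of even
spheres have degree one.

The coefficient in the third formula is a unit when $i$ is a power of $p$.
Products of based classes vanish on a suspension, and hence so does
$\gamma_j$ unless $j$ is a power of $p$. We write $x=\gamma_1$ for the
identity map of $J$, so that $x^j=j!\,\gamma_j$.

The next proposition removes the self equivalence which appears in
\cite[Corollary 5.5]{G3}.

\begin{proposition}\label{h}
There is a map $h\colon F_n\to F_m$ with $h\partial\simeq\partial\gamma_p$.
\end{proposition}

\begin{proof}
Define $c\colon S^{2n}\times J\to S^{2m}$ by
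$c(-,w)=\Sigma^{2n-1}\gamma_{p-1}(w)$. By \eqref{divided},
$\gamma_p(aw)\simeq c(a,w)\gamma_p(w)$ on $S^{2n}\times J$. Moreover $c$
commutes with the degree $p$ maps on the coordinates $S^{2n-1}$. So
$(a,w)\mapsto(c(a,w),\gamma_p(w))$ and $\gamma_p$ define a map between the
pushouts \eqref{push}.
\end{proof}

A map $\kappa\colon Y\to S^d_\infty$ is a family of maps $S^1\to S^{d+1}$.
For a fibration of pointed spaces $Q\to Y$ it induces a fiberwise map
$\kappa^*\colon\Om^{d+1}Q\to\Om Q$. On a loop space this is multiplication by
$\kappa$ in the sense above. We say that $\kappa$ \emph{kills} $Q$ if
$\kappa^*$ has a fiberwise pointed null homotopy. In that case every multiple
$\alpha\cdot\kappa$ kills $Q$ and its loop spaces.

Let $C_\kappa$ be the fiberwise mapping cone of $\kappa$, and put
$V\{\kappa\}=\Map_*(C_\kappa,V)$. There is a fiberwise fibration sequence
\begin{equation}\label{cone}
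\Om^{d+2}V\xrightarrow{\kappa^*}\Om^2V\to V\{\kappa\}\to\Om^{d+1}V
\xrightarrow{\kappa^*}\Om V .
\end{equation}
By Lemma \ref{kill} of the Appendix, $\kappa$ kills $V\{\kappa\}$.

\section{Fibrations over the James construction}

In this section we give a method for trivializing fibrations over
$B=A_\infty\times Y$, where $A=S^a=\Sigma A_0$. Let
$\mu\colon A\times B\to B$ be left multiplication. For fibrations $E$ and $V$
over the same base, $V^E$ is the fibration with fibers $\Map(E_b,V_b)$.

\begin{lemma}\label{triv}
Suppose that $\mu$ lifts to a map $A\times E\to E$ which is the identity on
$*\times E$. Then there is an $A$--equivariant fiber homotopy equivalence
$A_\infty\times E|_Y\to E$ which is the identity over $*\times Y$.
\end{lemma}

\begin{proof}
Iterating the lift gives a map $A_\infty\times E|_Y\to E$ over $B$. It is an
equivalence on fibers because $A_\infty$ is connected.
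\end{proof}

For any fibration $E\to B$ we have $\mu^*E\simeq E\cup_\theta(CA_0\times E)$,
where the \emph{clutching map} $\theta\colon A_0\times E\to E$ is fiberwise
and is the identity on $*\times E$. We will always be in the following
situation:
\begin{equation}\label{clutch}
\theta(t,\xi)=c_y(t)\,\xi ,
\end{equation}
where a sphere $S$ acts fiberwise on $E$ with $*$ acting as the identity, and
$c_y\colon A_0\to S$ is a family of based maps indexed by $Y$.

The main example is the homotopy fiber $E$ of
\begin{equation}\label{example}
e\colon A_\infty\times Y\to S^{a+b}_\infty,\qquad e(w,y)=w\cdot\beta(y),
\end{equation}
for a map $\beta\colon Y\to S^b_\infty$. Here
$S=S^{a+b-1}\subset\Om S^{a+b}_\infty$ acts on paths by pointwise
multiplication, and $c=\Sigma^{a-2}\beta$.

Let $V\to Y$ be a fibration of abelian H--spaces. For $w\colon E_b\to V_y$
define the \emph{difference} $Dw\colon E_b\to\Map_*(S,V_y)$ by
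\[
w(s\xi)\simeq w(\xi)+Dw(\xi)(s).
\]
This is continuous in $w$ and additive up to homotopy. We call $w$
\emph{invariant} if $Dw$ is null. By \eqref{clutch}, extensions of $w$ over
$\mu^*E$ correspond to null homotopies of $c^*Dw$. This gives:

\begin{lemma}\label{one}
If $c^*\colon\Map_*(S,V)\to\Map_*(A_0,V)$ is fiberwise null homotopic, then
Lemma \ref{triv} applies to $V^E$.\qed
\end{lemma}

\begin{proposition}\label{retract}
Let $\kappa\colon J\to S^d_\infty$, and let $U\to J$ be the homotopy fiber of
$x\cdot\kappa$. If $Q\to J$ is a fibration of abelian H--spaces which is
killed by $\kappa$, then the inclusion of the constants $Q\to Q^U$ has a
fiberwise pointed left homotopy inverse.
\end{proposition}

\begin{proof}
Take $A=S^{2n}$, $Y=J$ and $\beta=\kappa$ in \eqref{example}. Lemma \ref{one}
followed by evaluation at the constant path gives a fiberwise map
$\rho\colon Q^E\to Q$ over $J\times J$. Subtracting $\rho(0)$ makes it
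pointed. Its restriction to the constants is the identity over $*\times J$,
so it is a fiber homotopy equivalence. Compose with the inverse and restrict
to the diagonal, where $E$ is $U$.
\end{proof}

\begin{corollary}\label{detect}
Let $V$ be an abelian H--space, and let $U_2\to J$ be the homotopy fiber of
$x^2$. A class in $[J,\Om^2V]$ which vanishes on $U_2$ is a multiple of $x$.
\end{corollary}

\begin{proof}
By Proposition \ref{retract} with $\kappa=x$, the induced section of
$V\{x\}$ is null. Now use \eqref{cone}.
\end{proof}

We will twice use the following remark. If $N$ is a pointed null homotopy of
a map $\phi$ and $\eta$ is a null homotopy of $u$, then
\begin{equation}\label{two}
\phi\eta\simeq N(u)\quad\text{as null homotopies of }\phi u .
\end{equation}

\begin{proposition}\label{overF}
Let $\cE\to F_n$ be a fibration with fiber $\cE_*$, and let $V$ be an abelian
H--space of exponent $p$.
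\begin{enumerate}
\item[(a)] Every map $\cE_*\to V$ extends over $\partial^*\cE$.
\item[(b)] A map $w\colon\cE\to V$ which is null on $\cE_*$ is null on
$\partial^*\cE$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $E=\partial^*\cE$. By \eqref{push}, $\mu^*E$ is pulled back along
$p\times1$ from a fibration $E'$ over $S^{2n}\times J$. So \eqref{clutch}
holds, with $S=S^{2n-1}$ acting by the clutching map of $E'$, and $c$ of
degree $p$. Choose a pointed null homotopy $N$ of $c^*$. Lemma \ref{one}
trivializes $V^E$, which proves (a).

In (b), the extension of $w|_E$ over $E'$ gives a null homotopy $\eta$ of
$Dw$, and $\mu^*w$ is the extension defined by $c^*\eta$. By \eqref{two} this
is the extension defined by $N(Dw)$. So in the trivialization $w$ becomes a
map $w'\colon J\to\Map(\cE_*,V)$ with $w'(au)\simeq w'(u)$ on
$S^{2n}\times J$. Such a map is homotopic to a constant on each $(S^{2n})^j$,
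and hence on $J$. The same holds for the zero map, and the two constants are
homotopic.
\end{proof}

\begin{corollary}\label{Hmap}
$f\colon X_n\to BW_n$ is an H--map.
\end{corollary}

\begin{proof}
The loop space $X_n$ acts on $E_n$. Consider
$\nu^E(\xi\eta)-f(\xi)-\nu^E(\eta)$ on $X_n\times E_n$, which fibers over
$F_n$ by its second factor. This class vanishes on $\Om J\times\Om J$ since
$\nu$ is an H--map. By (b), applied to $\Om J\times E_n$, it vanishes on
$\Om J\times X_n$. As $X_n$ is homotopy commutative, it vanishes on
$X_n\times\Om J$. By (b) again it vanishes on $X_n\times X_n$.
\end{proof}

\section{Descent to $\Om S^{2n+1}$}\label{descent}

In this section we factor $p\gamma_p$ as a product $v\cdot\lambda$ of classes
on $J$, and vary the two factors independently. We choose them as follows.
\[
\begin{array}{llll}
p\ge5: & v=ux^2, & \kappa=x^{p-3}, & A=S^{4n};\\
p=3,\ n\ge2:\quad & v=ux, & \kappa=x, & A=S^{2n}.
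\end{array}
\]
In both cases $\lambda=x\cdot\kappa$, and $u$ is the unit for which
$v\cdot\lambda=p\gamma_p$. Thus $v\colon J\to A_\infty$, and $A=S^a$ with
$a\ge4$. The class $\kappa\cdot\lambda$ is a multiple of $x^p$, so it is
divisible by $p$. Write $d$ and $l$ for the degrees of $\kappa$ and
$\lambda$, so that $a+l=2m$.

Let $U\to J$ be the homotopy fiber of $\lambda$. A choice of homotopy
$v\cdot\lambda\simeq p\gamma_p$ determines a lift $\sigma\colon U\to X_m$ of
$\gamma_p$.

\begin{theorem}\label{desc}
There are maps $\delta\colon J\to W$ and $\Delta\colon A_\infty\times U\to W$
such that, as maps $U\to W$,
\[
\Delta(*,-)\simeq f\sigma\qquad\text{and}\qquad
\Delta(v(-),-)\simeq\delta|_U .
\]
\end{theorem}

Let $E\to B=A_\infty\times J$ be the fibration \eqref{example} with
$\beta=\lambda$. Thus $S=S^{2m-1}$ and $c=\Sigma^{a-2}\lambda$. Lemma
\ref{one} does not apply to $W^E$, since $\lambda$ does not kill $W$. We
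construct a substitute.

Put $W_0=\Om^{a-4}W$. The cofibration
$C_\kappa\to C_{\kappa\cdot\lambda}\to\Sigma^dC_\lambda$ gives a fibration
sequence over $J$
\[
Q'=(\Om^dW_0)\{\lambda\}\longrightarrow W_0\{\kappa\cdot\lambda\}
\xrightarrow{\ \phi\ }Q=W_0\{\kappa\}.
\]
By Lemma \ref{kill}, $\lambda$ kills both $Q'$ and $Q$. Since $W$ has
exponent $p$, the class $\kappa\cdot\lambda$ kills $W_0$. So \eqref{cone}
splits, and gives a fiberwise pointed equivalence
\[
W_0\{\kappa\cdot\lambda\}\simeq J\times\Om^{a-2}V,\qquad
V=W\times\Om^{d+l-1}W .
\]
By Proposition \ref{retract}, $\phi$ factors up to fiberwise pointed homotopy
as
\[
\Om^{a-2}V\longrightarrow(\Om^{a-2}V)^U\xrightarrow{\ \psi\ }Q ,
\]
and we take $\phi$ to be this composition. We use the same letters for the
iterated loops of $\phi$ and $\psi$, which are H--maps. All maps into $Q$ are
understood to be over $J$.

For $w\colon E_b\to V$, the difference $Dw$ takes values in
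$\Map_*(S,V)=\Om^{l+1}\Om^{a-2}V$. So $\phi Dw$ takes values in
$\Om^{l+1}Q$. Let $\cN\to B$ be the fibration whose fiber $\cN_b$ consists of
the pairs $(w,\eta)$, where $w\colon E_b\to V$ and $\eta$ is a null homotopy
of $\phi Dw$.

\begin{lemma}\label{key}
Lemma \ref{triv} applies to $\cN$.
\end{lemma}

\begin{proof}
Let $\bE$ be the pull back of $E$ to $\cN$, and let $\hE\supset\bE$ be the
pull back of $\mu^*E$ to $A\times\cN$. There is a tautological map
$w\colon\bE\to V$ with a null homotopy $\eta$ of $\phi Dw$. It suffices to
extend $w$ to a map $\hat w\colon\hE\to V$ with $\phi D\hat w$ null. The null
homotopy can then be adjusted to extend $\eta$. Indeed $\lambda$ kills $Q$,
so every map $\bE\to\Om^{l+2}Q$ extends over $\hE$.

\emph{Step 1: $Dw$ is invariant.} The class $DDw$ is defined on
$S\wedge S\wedge\bE_+$. Its pull back to $S\times S\times\bE$, which
determines it, is
\[
w(s_1s_2\xi)-w(s_1\xi)-w(s_2\xi)+w(\xi).
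\]
This is symmetric in $s_1$ and $s_2$, because $\Om J'$ is homotopy
commutative. The transposition of $S\wedge S$ has degree $-1$ and $p$ is odd,
so $DDw=0$.

\emph{Step 2: the choice of $\hat w$.} The pair $(Dw,\eta)$ is a map into
$\Om^{l+1}Q'$. As $\lambda$ kills $Q'$, there is a null homotopy $N$ of
$c^*Dw$ with $\phi N\simeq c^*\eta$. Let $\hat w$ be the extension defined by
$N$. If $N_Q$ is a pointed null homotopy of $\lambda^*$ on $Q$, then
\eqref{two} gives
\begin{equation}\label{N}
\phi N\simeq N_Q(\phi Dw).
\end{equation}

\emph{Step 3: pulling back to $U$.} A subscript $U$ denotes the pull back
along $U\to J$ in the second factor of $B$. Over $U$ the family $c$ has a
canonical null homotopy. It gives an $S$--equivariant trivialization
$\hE_U\simeq A\times\bE_U$, with projection $r\colon\hE_U\to\bE_U$. It also
gives a null homotopy $N_U(Dw)$ of $c^*Dw$, and the extension defined by this
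null homotopy is $wr$. Hence on $\hE_U$
\[
\hat w\simeq wr+\omega,\qquad
\omega=N-N_U(Dw)\colon\bE_U\to\Om^aV,
\]
where $\omega$ is regarded as a map on $\hE_U/\bE_U=A\wedge(\bE_U)_+$. A map
on $\hE_U$ is a map on $\hE$ whose values are functions on the fibers of $U$.
So we may apply $\psi$ to its difference, and we get
\[
\phi D\hat w\simeq\psi\bigl((Dw)r\bigr)+\psi D\omega .
\]
We show that both terms vanish.

\emph{Step 4: the second term.} Since $\psi$ is an H--map applied pointwise,
$\psi D\omega$ is given by $D(\psi\omega)$. (The two placements of the $a-2$
loop coordinates differ by a permutation of degree one.) By \eqref{N},
\[
\psi\omega\simeq N_Q(\phi Dw)-\psi N_U(Dw).
\]
The right side is $Dw$ followed by a fiberwise map
$\Om^{l+1}\Om^{a-2}V\to\Om^2Q$ over $J$. By Step 1 it is invariant, so
$D(\psi\omega)=0$.

\emph{Step 5: the first term.} Let $\bE'=\bE\cup(CS\times\bE)$ be the pull
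back of the path fibration of $J'$ along the map $S^{2m}\times\cN\to J'$,
$(s,b)\mapsto s\,e(b)$. The family $\Sigma c$ induces
$\bar c\colon\hE\to\bE'$, and over $U$ this map is homotopic to $r$ followed
by the inclusion. By Step 1, $Dw$ extends to a map $w'$ on $\bE'$. Therefore
\[
\psi\bigl((Dw)r\bigr)\simeq\psi(w'\bar c)=\phi w'\bar c .
\]
Now $\phi w'$ is null on $\bE$, so it is given by a map
$\bE\to\Map_*(S^{2m},\Om^{l+1}Q)$. Composition with $\bar c$ applies
$(\Sigma c)^*$ to this map. The result is null since $\lambda$ kills $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{desc}]
Let $\Theta\colon\cN\to W$ be the retraction onto $\cN|_{*\times J}$ given by
Lemma \ref{key}, followed by evaluation at the constant path and projection
from $V$ to $W$. Let $\mathcal I\to B$ be the fibration of pairs consisting
of a map $w\colon E_b\to V$ and a null homotopy of $Dw$. It maps to $\cN$,
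and it is pulled back along $e$ from a fibration over $J'$.

Over the graph of $v$ we have $E\simeq\gamma_p^*X_m$. The map $(f,0)$ to $V$
is invariant, by Corollary \ref{Hmap} and because $\nu E^2$ is null. So it
defines a section of $\mathcal I$ over the graph. Let $\delta$ be $\Theta$
applied to this section.

Over $A_\infty\times U$ the map $e$ is null homotopic relative to
$*\times U$, and this trivializes $\mathcal I$. Extend the section from the
graph to $A_\infty\times U$ so that it is constant in the first variable. Let
$\Delta$ be $\Theta$ applied to the extension. On the graph $\Delta$ is
$\delta$. On $*\times U$ it is the value of $f$ on the path given by the null
homotopy of $v\cdot\lambda$, which is $f\sigma$.
\end{proof}

\section{On the composition $\pi_{np}\circ\Om\gamma_p$}

From here until Section 8 we assume $p\ge5$, and write $S=S^{2m-1}$. By
\eqref{expand},
\[
\delta=\sum_{j\ge1}\gamma_j\cdot\delta_j,\qquad\delta_j\in\pi_{2nj}(W).
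\]

\begin{proposition}\label{coeff}
If $p$ divides $j$, then $\delta_jq\colon P^{2nj}\to W$ lifts through
$\nu\colon\Om J'\to W$.
\end{proposition}

\begin{proof}
Let $Z$ be the suspension of the $(2m-1)$--skeleton of $\Om J$, and let
$z\colon Z\to J$ be the evaluation. (If $n=1$, use the subcomplex
$S^1\vee P^{2p-1}$.) Then $Z/S^{2n}=P^{2m}$, and $z$ is onto in
$H_{2m}(\ ;\Z/p)$. Also $\gamma_i(z)=0$ for $i\ne0,1,p$.

The adjoint of $x(z)$ retracts $\Sigma Z$ onto $S^{2n+1}$. So there is a map
$P^{2m+1}\to\Sigma Z$ whose compositions with the adjoints of $x(z)$ and
$\gamma_p(z)$ are $0$ and $q$. For an abelian H--space $V$ define a
homomorphism
\[
\Lambda\colon[Z,V]\to[P^{2m},V]
\]
as follows: subtract the value at the base point, extend multiplicatively to
$\Om\Sigma Z$, and restrict along $P^{2m}\to\Om\Sigma Z$. This is natural for
H--maps, and
\[
\Lambda(\gamma_p(z)\cdot b)=bq\quad(b\in\pi_{2m}V),\qquad
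\Lambda(x(z)\cdot b)=0\quad(b\in[Z,\Om^{2n}V]).
\]
In the second formula $b$ may be replaced by its value at the base point,
because $Z$ is a suspension.

Now consider the product map $(z,y)\mapsto zy$ from $Z\times U_2$ to $J$.
Both $x(z)$ and $x(y)$ have square zero, and $p-2\ge3$. So \eqref{divided}
gives
\[
\lambda(zy)=0,\qquad v(zy)=2u\,x(z)\cdot x(y),\qquad
\gamma_p(zy)=\gamma_p(z)+\gamma_p(y).
\]
By the first equation the product map lifts to
$\tilde\mu\colon Z\times U_2\to U$. By the second, $v(zy)$ lies in a finite
James filtration and $\gamma_j(v(zy))=0$ for $j\ge2$. Expanding $\Delta$ by
\eqref{expand}, we obtain
\[
\delta(zy)=f\sigma\tilde\mu+x(z)\cdot b
\]
for some $b$. By the third equation, $\sigma\tilde\mu$ differs from the sum
of its restrictions to $Z$ and $U_2$ by a class which comes from $\Om J'$.
Now $f$ is an H--map, and it is null on $Z$ for dimensional reasons. So
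$f\sigma\tilde\mu$ is the sum of a class pulled back from $U_2$ and a class
in the image of $\nu_*$.

Apply $\Lambda$ with $V=\Map(U_2,W)$. By \eqref{divided}, the coefficient of
$\gamma_p(z)$ in $\delta(zy)$ is $\sum_j\gamma_j(y)\cdot\delta_{j+p}$. Hence
the class
\[
\sum_{j\ge0}\gamma_j\cdot(\delta_{j+p}q)\in[J,\Map_*(P^{2m},W)]
\]
lies in the image of $\nu_*$ after pulling back to $U_2$. Compose it with the
connecting map $\Om W\to S$. The result is a class in
$[J,\Map_*(P^{2m-1},S)]$ which vanishes on $U_2$. By Corollary \ref{detect}
it equals
\[
x\cdot\sum_{j\ge0}\gamma_j\cdot b_j=\sum_{j\ge1}j\,\gamma_j\cdot b_{j-1}
\]
for certain $b_j\in\pi_*(S;\Z/p)$. These groups are killed by $p$. So when
$p$ divides $j$, the connecting map annihilates $\delta_{j+p}q$, which
therefore lifts through $\nu$.
\end{proof}

\begin{proposition}\label{lift}
Let $K$ be a connected finite complex and $z\colon\Sigma K\to J$. Suppose that
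$\gamma_{p^k}(z)$ lifts to $\Om P^{2np^k+1}$ for each $k\ge2$. Then for any
lift $\tilde z\colon\Sigma K\to U$ of $z$ there is a class
$\beta\in[\Sigma K,\Om J']$ with
\[
f\sigma\tilde z=\nu\beta\qquad\text{and}\qquad p\beta=0 .
\]
In particular $\gamma_p(z)$ lifts to $T_m$.
\end{proposition}

\begin{proof}
Products vanish on $\Sigma K$, so $\tilde z$ exists and $v(z)=0$. Also
$\delta_1=\delta_p=0$ by the connectivity of $W$. By Theorem \ref{desc},
\[
f\sigma\tilde z=\delta(z)=\sum_{k\ge2}\gamma_{p^k}(z)\cdot\delta_{p^k}.
\]
Let $z_k\colon\Sigma K\to\Om\Sigma P^{2np^k}$ lift $\gamma_{p^k}(z)$. Let
$b_k\colon\Om\Sigma P^{2np^k}\to\Om J'$ be the multiplicative extension of a
lift of $\delta_{p^k}q$. Then $pb_k=0$, and the $k$th term of the sum is
$\nu b_kz_k$. Put $\beta=\sum b_kz_k$. Then $\sigma\tilde z-\beta$ lifts
$\gamma_p(z)$ and is annihilated by $f$.
\end{proof}

\section{Factorization of $\partial_n$}

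In this section we prove Theorems \ref{A} and \ref{B}. We begin by choosing
projections of $\Om F_n$ onto the factors $Y_k=S^{2np^k-1}\{p^2\}$.

Put $\chi=\varphi_0\circ\Om h\colon\Om F_n\to S$. By Proposition \ref{h},
$\chi\partial_n\simeq\pi_m\Om\gamma_p$. Since $S$ is abelian, $[\Om F_n,S]$ is
the group of H--maps $\Om\Sigma\Om F_n\to S$. By the splitting of
$\Sigma\Om F_n$ this group is killed by $p^2$. So $\chi$ lifts to a map
$\varphi_1\colon\Om F_n\to Y_1$. Do this for every $n$, and put
\[
\varphi_k=\varphi_1\circ\Om h^{k-1}\colon\Om F_n\to\Om F_{np^{k-1}}\to Y_k .
\]

\begin{lemma}\label{exchange}
For each $N$ there is an equivalence \eqref{split} whose component in $Y_k$
is $\varphi_k$ for $1\le k\le N$, and whose component in $\Om P_n$ factors
through $\Om P^{2n+1}$.
\end{lemma}

\begin{proof}
In any product decomposition, the projection onto a factor may be replaced by
a map which restricts to an equivalence on that factor. Do this first for
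$\Om P_n$, and then for $Y_1,\dots,Y_N$ in turn. It suffices to show that
$\varphi_k\iota$ is an equivalence for every map $\iota\colon Y_k\to\Om F_n$
with a left homotopy inverse.

The generator $\tau$ of $H_{2np^k-1}(Y_k;\Z/p)$ is primitive and is nonzero in
Bockstein homology. So $\iota_*\tau$ is a unit multiple of $\tau_k$ modulo
the image of the Bockstein, and it has nonzero homology suspension. The
composition $\Om F_n\to Y_k\to S^{2np^k-1}\to\Om^2S^{2np^k+1}$ is
$\Om(\epsilon h^k)$. The map $\epsilon h^k$ has unit degree in dimension
$2np^k$, since $\epsilon h^k\partial$ is a unit multiple of $p\gamma_{p^k}$.
Hence $(\varphi_k\iota)_*\tau\ne0$.

Now $H^*(Y_k;\Z/p)$ is the tensor product of an exterior algebra on the dual
$t$ of $\tau$ and a divided power algebra with basis $s_j$. The second
Bockstein sends $s_j$ to a unit multiple of $s_{j-1}t$. By induction on $j$,
a self map which is nonzero on $t$ is a cohomology isomorphism.
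\end{proof}

\begin{theorem}\label{finite}
For every $n$, every connected finite complex $K$ and every
$g\colon K\to\Om^2S^{2n+1}$:
\[
\text{\rm(i)}\quad\partial_ng\simeq i\pi_ng,\qquad\qquad
\text{\rm(ii)}\quad\pi_{np}\circ\Om\gamma_p\circ g\simeq* .
\]
\end{theorem}

We use induction on $\dim K$ and, for fixed $K$, downward induction on $n$.
There is nothing to prove when $2n-1>\dim K$. So fix $n$, $K$ and $g$. Assume
the theorem for complexes of lower dimension, and for $K$ with $n$ replaced
by $np^k$, $k\ge1$.

Let $z$ be the adjoint of $g$. For $k\ge2$, the class $\gamma_{p^k}(z)$ is a
unit multiple of $\gamma_p(\gamma_{p^{k-1}}(z))$. By (ii) for $np^{k-1}$ and
(i) for $np^k$, it is null in $F_{np^k}$, so it lifts to $\Om P^{2np^k+1}$.
Thus Proposition \ref{lift} applies, and this proves (ii).

For (i) we need two lemmas. Let $\bar T\to\bar X\to J$ be the pull backs of
$T_m\to X_m\to J'$ along $\gamma_p$. There are fibrations
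$S\to\bar T\to J$ and $\bar T\to\bar X\xrightarrow{f}W$.

\begin{lemma}\label{power}
The map $g$ has a lift $\tilde g\colon K\to\Om\bar T$ whose $p$th power is a
product $b\,(\iota\circ\pi_ng)$. Here $\iota$ is a map
$S^{2n-1}\to\Om\bar T$, and $b$ comes from a class in $[K,\Om S]$ with
$pb=0$.
\end{lemma}

\begin{proof}
Let $U_3\to J$ be the homotopy pull back of the fat wedge $J^{(3)}\subset J^3$
along the diagonal. Since $\lambda=x^{p-2}$ vanishes on $U_3$, there are maps
$U_3\to U\to\bar X$ over $J$.

The three axes give pairwise commuting homomorphisms
$[K,\Om J]\to[K,\Om J^{(3)}]$. Their product is a homomorphic section of
$[K,\Om J^{(3)}]\to[K,\Om J^3]$. The corresponding map of double loop spaces
is also split, so $[K,\Om U_3]$ is a fiber product of groups. We obtain a
homomorphic section $s\colon[K,\Om J]\to[K,\Om\bar X]$, natural in $K$.

By Proposition \ref{lift}, $\Om f\circ s(g)=\Om\nu\circ\beta$ for some
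$\beta\in[K,\Om^2J']$ with $p\beta=0$. The image of $\beta$ in
$[K,\Om\bar X]$ is central, because $\bar X$ is the fiber of a map $J\to J'$.
So $s(g)\beta^{-1}$ lifts to a map $\tilde g\colon K\to\Om\bar T$, and its
$p$th power is
\[
s(g^p)=s(E^2)\circ\pi_ng .
\]
For dimensional reasons $s(E^2)$ lifts to a map
$\iota\colon S^{2n-1}\to\Om\bar T$. Then
$\tilde g^p(\iota\circ\pi_ng)^{-1}$ comes from $[K,\Om^2W]$, a group of
exponent $p$. Finally, $\Om W\to\bar T$ factors through $S$.
\end{proof}

\begin{lemma}\label{phi1}
$\varphi_1\partial_ng$ is null homotopic.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the homotopy fiber of $\bar T\to J\to F_n$, so that there is
a fibration $\Om F_n\to\Gamma\to\bar T$. The space $\Gamma$ maps to the fiber
$\Om P^{2n+1}$ of $\partial$. By Proposition \ref{h} it also maps to the
fiber $S$ of $R_m\to F_m$, by a map $\hat\chi$ which extends $\chi$.

The map $\varphi_1$ consists of $\chi$ and a null homotopy of $p(p\chi)$.
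With the same null homotopy, $p\chi$ is a map $\Om F_n\to S\{p\}$. By
Proposition \ref{overF}(a), applied to the path fibration, this map extends
over $\Om P^{2n+1}$. Let $\tilde\chi\colon\Gamma\to S$ be the projection of
the extension. Then there is a map $\zeta$ with
\[
p\hat\chi\simeq\tilde\chi+\zeta\quad\text{rel }\Om F_n,\qquad
\zeta\colon\Gamma/\Om F_n\to S .
\]
The given null homotopy of $p\tilde\chi$ on $\Om F_n$ extends over $\Gamma$.
So the obstruction to extending $\varphi_1$ to a lift of $\hat\chi$ is
$p\zeta$. The fiber $S$ of $\bar T\to J$ lifts to $\Gamma$. On it $\hat\chi$
is the identity and $\tilde\chi$ is constant, so $\zeta$ has degree $p$
there.

Given $y\colon K\to\Om\bar T$ and $t\colon K\to\Om F_n$, lift the loops $y$
to paths in $\Gamma$ starting at $t$. This gives a map
$\Sigma K\to\Gamma/\Om F_n$. Let $L(y,t)\in[\Sigma K,S]$ be its composition
with $\zeta$. Write $\bar y$ for the image of $y$ in $\Om F_n$. Then
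\begin{equation}\label{cocycle}
L(y_1y_2,t)=L(y_1,t)+L(y_2,t\bar y_1).
\end{equation}
Up to sign, $\varphi_1\bar y$ is the image of $pL(y,*)$ under the connecting
map $\Om S\to S\{p^2\}$. It therefore suffices to show that $pL(\tilde g,*)$
is divisible by $p^2$.

By Lemma \ref{power} and \eqref{cocycle},
\[
L(\tilde g^p,*)=L(b,*)+L(\iota\circ\pi_ng,*)=0 .
\]
Here $\bar b$ is constant, the first term is $pb$, and the second term
factors through a map $S^{2n}\to S^{2m-1}$. On the other hand,
\eqref{cocycle} gives
\[
L(\tilde g^p,*)=\sum_{k=0}^{p-1}L\bigl(\tilde g,(\partial_ng)^k\bigr).
\]
The class $L(\tilde g,t)$ is a composition
\[
\Sigma K\longrightarrow\Sigma K\wedge K_+\xrightarrow{1\wedge t}
\Sigma K\wedge(\Om F_n)_+\longrightarrow S ,
\]
whose last map does not depend on $t$. The diagonal compresses into
$\Sigma K\wedge K'_+$, where $K'$ is the skeleton of $K$ of codimension one.
On $K'$ we have $(\partial_ng)^k\simeq i\circ k\circ\pi_ng$ by induction.

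Restricted to $\Sigma K\wedge S^{2n-1}_+$, the last map is the sum of
$L(\tilde g,*)$ and a map $\ell\colon\Sigma K\wedge S^{2n-1}\to S$. So the
$k$th term of the sum is $L(\tilde g,*)+k\ell'$, where $\ell'$ is pulled back
from
\[
\ell\circ(1\wedge\pi_n)\in[\Sigma K\wedge\Om J,S].
\]
This last class is divisible by $p$. Indeed $\Sigma^2\pi_n$ is $p$ times the
evaluation map, since $E^2\pi_n\simeq p$, and $\ell$ extends to an H--map on
$\Om\Sigma(\Sigma K\wedge S^{2n-1})$. Therefore
\[
pL(\tilde g,*)=-\tbinom p2\ell'
\]
is divisible by $p^2$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{finite}]
For $k\ge2$, Proposition \ref{h} shows that $\varphi_k\partial_ng$ has the
form $\varphi_1\partial_{np^{k-1}}g'$. By (i) for $np^{k-1}$ it factors
through the bottom cell of $\Om F_{np^{k-1}}$, so it is null. Apply Lemma
\ref{exchange} with $N$ so large that $[K,Y_k]=0$ for $k>N$. Then every
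component of $\partial_ng$ is null except the first. By connectivity the same
is true of $i$, whose first component is an equivalence. So
$\partial_ng\simeq ig''$ for some $g''$. Composing with $\varphi_0$ gives
$g''\simeq\pi_ng$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
By Theorem \ref{finite}, the components of $\partial_n$ in $Y_k$ and
$\Om P_n$ are null on every skeleton. These spaces have finite homotopy
groups, so the components are null. Thus $\partial_n$ factors through $i$,
and composing with $\varphi_0$ gives $\partial_n\simeq i\pi_n$. Taking the
fiber of $\partial_n$ gives the splitting of $\Om^2P^{2n+1}$.

Next, $\pi_m\Om\gamma_p\simeq\chi\partial_n\simeq\chi i\pi_n$ is null by
connectivity. Hence so is $\partial_m\Om\gamma_p\simeq i\pi_m\Om\gamma_p$,
and $\Om\gamma_p$ lifts to $\Om^2P^{2m+1}$.

The rest is Gray's argument \cite[Proposition 9.3(d)]{G3}. By \cite{G2},
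$\Sigma^2\nu$ has a right homotopy inverse. Composing it with the adjoint of
the lift gives a map $BW_n\to\Om^2P^{2m+1}\to\Om T_m$ which is an isomorphism
on $H_{2m-2}$. Any such map is a homotopy equivalence, by the atomicity
theorem of \cite{GT1}.
\end{proof}

\section{The prime $3$}

In this section we prove Theorem \ref{C}. Since
$W_1\simeq\Om^3S^3\langle3\rangle$, we may assume $n\ge2$, so that Theorem
\ref{desc} applies.

Let $z\colon\Sigma\Om J\to J$ be the evaluation, and lift it to
$\tilde z\colon\Sigma\Om J\to U$. The diagonal of a suspension compresses
into the wedge, so
\[
\delta(z)=\Delta(v(z),\tilde z)=f\sigma\tilde z+\Delta(v(z),*).
\]
Thus $f\sigma\tilde z$ is pulled back from a class in $[J,W]$. In the
expansion \eqref{expand} of this class, only the terms $\gamma_{3^k}$ with
$k\ge1$ contribute on a suspension. By \eqref{divided} these factor through
$\gamma_3$. As $W$ has finite homotopy groups, there are no phantom maps to
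consider. Hence $f\sigma\tilde z=t\gamma_3z$ for some $t\colon J'\to W$.

Let $f'\colon X_m\to W$ be $f$ minus the pull back of $t$, and let $T'$ be
its fiber. The map $f'$ still extends $\nu$, so there is a fibration
\[
S^{2m-1}\to T'\to J'
\]
with $H_{2m-1}(T')=\Z/3$. Also $f'\sigma\tilde z=0$, so $\Om\gamma_3$ lifts
to $\Om T'$. Writing $S^{2n}_{(2)}$ for the second James filtration, we get a
diagram of fibrations
\[
\begin{CD}
\Om S^{2n}_{(2)} @>>> \Om J @>{\Om\gamma_3}>> \Om J'\\
@VVV @VVV @|\\
\Om S^{2m-1} @>>> \Om T' @>>> \Om J'
\end{CD}
\]
In both rows the bottom class of $\Om J'$ transgresses to $3$ times a
generator. So the left vertical map is an isomorphism on $H_{2m-2}$.

By Toda \cite{To}, $H^*(\Om S^{2n}_{(2)};\Z_{(3)})$ is the tensor product of
an exterior algebra on a class of degree $2n-1$ and a divided power algebra
on a class of degree $2m-2$. It is therefore free over $H^*(\Om S^{2m-1})$.
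By the Eilenberg--Moore spectral sequence, the common fiber of the vertical
maps is $S^{2n-1}$. We have a fibration
\[
S^{2n-1}\xrightarrow{E^2}\Om^2S^{2n+1}\longrightarrow\Om T',
\]
and $W_n\simeq\Om^2T'$.\qed

\appendix
\section{Appendix}

We prove the fiberwise form of the familiar fact that, away from $2$, a map
of spheres acts trivially on its own mapping cone.

\begin{lemma}\label{kill}
If $d$ is even, $\kappa\colon Y\to S^d_\infty$, and $V$ is an H--space, then
$\kappa$ kills $V\{\kappa\}$.
\end{lemma}

\begin{proof}
Write $C=C_\kappa$ and work fiberwise. The map $\kappa^*$ is induced by the
first map of the cofibration
\[
C\wedge S^1\xrightarrow{1\wedge\kappa}C\wedge S^{d+1}\longrightarrow
C\wedge C .
\]
As $V$ is a retract of $\Om\Sigma V$, it suffices to show that
$\Sigma(1\wedge\kappa)$ is null.

Let $\tau$ be the transposition of $C\wedge C$, and let $L$ be the mapping
telescope of $1-\tau$ on $\Sigma C\wedge C$. A fiber of $C$ has homology
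generators $u$ and $w$ of dimensions $d+1$ and $2$. Since $u$ has odd
dimension, $1-\tau$ sends $u\otimes u$ to $2u\otimes u$. It sends
$w\otimes u$ to $w\otimes u-u\otimes w$ and $w\otimes w$ to $0$, and
$(1-\tau)^2=2(1-\tau)$. So $\Sigma C\wedge S^{d+1}\to L$ is a homology
isomorphism on simply connected fibers, and hence a fiberwise equivalence.
Its composition with $\Sigma(1\wedge\kappa)$ is null, which proves the lemma.
\end{proof}

\end{document}
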